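\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\gA}{\mathfrak{A}}
\newcommand{\gM}{\mathfrak{M}}
\newcommand{\gZ}{\mathfrak{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pscal}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\Lim}{Lim}

\title[Return to equilibrium for an interacting Fermi gas]{Return to equilibrium for an interacting Fermi gas with free leads, at arbitrary coupling}
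\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove return to equilibrium for fermions in $\R^d$, $d\geq2$, with a smooth repulsive pair potential and a bounded external potential. The coupling strength, the chemical potential and the positive temperature are arbitrary, and there is no ultraviolet cutoff. The potentials may act everywhere except in the far part of two opposite cones of arbitrarily small opening. In every thermodynamic limit, the Liouvillean is purely absolutely continuous apart from the kernel generated by the center of the algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A large quantum system in thermal equilibrium is expected to forget any local disturbance. If $\omega$ is the equilibrium state and $\tau_t$ the Heisenberg evolution, this means that
\begin{equation}
\lim_{t\to\pm\infty}\omega\big(B^*\tau_t(A)B\big)=\omega(A)
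\label{eq:intro}
\end{equation}
for every local observable $A$ and every local unitary $B$. The mathematical study of this \emph{return to equilibrium} goes back to Robinson~\cite{Robinson}; see~\cite{JPT,DJP} for recent accounts.

For fermions which interact with each other, the basic result is due to Botvich and Malyshev~\cite{BM}. They treated a small interaction acting on finitely many sites of a lattice. Their method was developed further in~\cite{AM,FMU,JOP,CMP}, in particular for continuum models. In all these works the interaction is a \emph{bounded} operator, it is \emph{localized}, and it is \emph{small}. The unperturbed system must also have no bound states. Strong interactions and bound states are singled out as open problems in~\cite{CMP}, in the related context of steady states. The classical spectral results for a small system coupled to a free field~\cite{JP,BFS} are perturbative as well. For translation-invariant interactions, some mixing properties are known in models with a momentum cutoff~\cite{NT}, and there are results in the Hartree approximation, starting with~\cite{LS}.

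An ordinary pair potential in the continuum is not covered by these methods, even if it is weak and acts only in a ball. It is an unbounded perturbation, and its dynamics is in general not norm continuous on the CAR algebra~\cite{Siebert1,Siebert2}.

Here we prove~\eqref{eq:intro} for ordinary repulsive pair potentials of any strength. The interaction need not be localized either. We only ask that it be switched off far away in two thin cones, which play the role of leads. It may therefore act on a fraction of the volume as close to $1$ as we wish. To our knowledge the result is new already for a weak interaction confined to a ball. The proof uses no series expansion. We show that the singular spectrum consists of quantities which cannot be detected from the leads, and then that fast particles detect everything.

\section{Return to equilibrium and its spectral form}

\subsection{The model and the main result}
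Let $d\geq2$, $\beta>0$ and $\mu\in\R$. The particles are spinless fermions in an external potential $U$, with the pair interaction
$$W(x,y)=\theta(x)\,w(x-y)\,\theta(y).$$
The following assumptions are in force throughout.

\smallskip
\noindent\textbf{(A1)} The function $w\in C_c^\infty(\R^d)$ is even and non-negative, and it has a strict local maximum at the origin.

\smallskip
\noindent\textbf{(A2)} The function $\theta\in C^\infty(\R^d,[0,1])$ is not identically zero, and $U\in L^\infty(\R^d,\R)$. There are $R>0$ and a non-empty open cone $\cK=-\cK\subset\R^d\setminus\{0\}$ such that $\theta$ and $U$ vanish outside
$$\Sigma:=\R^d\setminus\{x\in\cK:\ |x|>R\}.$$

Let $\Lambda_n$ be a sequence of cubes increasing to $\R^d$, and let $\cF(\Lambda)$ denote the fermionic Fock space over $L^2(\Lambda)$. With $h:=-\Delta/2-\mu$, the Hamiltonian on $\cF(\Lambda_n)$ is
$$H_n=\bigoplus_{N\geq0}\bigg(\sum_{j=1}^N\big(h_j+U(x_j)\big)+\sum_{1\leq j<k\leq N}W(x_j,x_k)\bigg),$$
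with Dirichlet boundary conditions. The Gibbs state and the dynamics are
$$\rho_n=\frac{e^{-\beta H_n}}{\tr e^{-\beta H_n}},\qquad \omega_n(A)=\tr(\rho_nA),\qquad \tau^n_t(A)=e^{itH_n}Ae^{-itH_n}.$$

The annihilation operator $a(f)$ is antilinear in $f$, and $A^\#$ stands for either $A$ or $A^*$. For a ball $D$, let $\gA(D)$ be the algebra of all bounded operators on $\cF(D)$. It acts on $\cF(\Lambda_n)\simeq\cF(D)\otimes\cF(\Lambda_n\setminus D)$ for large $n$, as the von Neumann algebra generated by the $a(f)$ with $f\in L^2(D)$. The elements of the algebras $\gA(D)$ are called \emph{local}.

\begin{theorem}[Return to equilibrium]\label{thm:return}
Let $A,B_1,\dots,B_m$ be local operators with $\sum_jB_j^*B_j=1$. After passing to any subsequence along which the limits in $n$ below exist for all $t$, we have
\begin{equation}
\boxed{\lim_{t\to\pm\infty}\ \lim_{n\to\infty}\ \sum_{j=1}^m\omega_n\big(B_j^*\,\tau_t^n(A)\,B_j\big)=\lim_{n\to\infty}\omega_n(A).}
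\label{eq:return}
\end{equation}
Such subsequences always exist.
\end{theorem}

The $B_j$ describe a local operation, for instance a unitary kick or a measurement. We do not assume that the infinite-volume equilibrium state is unique, nor that its spatial correlations decay.

\begin{remark}
The interacting region can be a ball, an infinite slab, or essentially the whole complement of two thin cones. On $\Sigma$ the potential $U$ is an arbitrary bounded function. It may be periodic or random there, and $h+U$ may have bound states.
\end{remark}

\subsection{Local bounds and the infinite system}
For a function $\varphi$ we write $N(\varphi)=\sum_j\varphi(x_j)$. For $z\in\Z^d$ let $Q_z=z+[0,1)^d$, and let $D_z$ be a ball centered at $z$, of fixed radius, which contains $Q_z+\supp w$. We set
$$N_z=N(\1_{D_z}),\qquad M_z=N(\theta\1_{D_z}),$$
and we call $T_z$ the second quantization of the form $\int_{D_z}|\nabla u|^2$. The next estimate takes the place of an ultraviolet cutoff. Here $S(\cdot|\cdot)$ is the relative entropy.

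\begin{proposition}[Local bounds]\label{prop:local}
Every state $\psi$ of finite energy on $\cF(\Lambda_n)$ satisfies
\begin{equation}
\psi\big(N_z+M_z^2+T_z\big)\leq C\big(1+S(\psi|\omega_n)\big),
\label{eq:local}
\end{equation}
with a constant independent of $\psi$, $z$ and $n$.
\end{proposition}

To take all limits at once, we fix an arbitrary free ultrafilter on the integers and denote by $\Lim$ the limit along it. This agrees with the usual limit whenever the latter exists.

\begin{proposition}[The infinite system]\label{prop:limit}
There are a Hilbert space $\cH$, a unit vector $\Omega$, a self-adjoint operator $L$ with $L\Omega=0$, and a representation of the local operators on $\cH$ which is normal on each $\gA(D)$, such that
\begin{equation}
\pscal{\Omega,\tau_{t_1}(A_1)\cdots\tau_{t_k}(A_k)\Omega}=\Lim_n\omega_n\big(\tau^n_{t_1}(A_1)\cdots\tau^n_{t_k}(A_k)\big)
\label{eq:Green}
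\end{equation}
for all local $A_j$, where $\tau_t(A):=e^{itL}Ae^{-itL}$. The functions on the right are equicontinuous in $t_1,\dots,t_k$.

The vector $\Omega$ is cyclic and separating for the von Neumann algebra $\gM$ generated by the $\tau_t(A)$, with $A$ local and $t\in\R$. The state $\omega=\pscal{\Omega,\cdot\,\Omega}$ is $\beta$-KMS on $\gM$, with modular operator $e^{-\beta L}$.
\end{proposition}

The operator $L$ is the \emph{Liouvillean}. We will not need to know whether $\gM$ is already generated by the operators at time zero. The symmetry $a(f)\mapsto-a(f)$ preserves~\eqref{eq:Green}, so it is implemented by a unitary involution $\Pi$ which fixes $\Omega$ and commutes with $L$.

\subsection{The spectrum of the Liouvillean}
The center $\gZ=\gM\cap\gM'$ describes the decomposition of $\omega$ into pure phases. It is pointwise fixed by $\tau_t$, as for every KMS state, and hence $\gZ\Omega\subset\ker L$. This accounts for all of the singular spectrum.

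\begin{theorem}[Absolutely continuous spectrum]\label{thm:spectrum}
We have
\begin{equation}
\boxed{\ker L=\overline{\gZ\Omega}\qquad\text{and}\qquad\cH_{\rm ac}(L)=(\gZ\Omega)^\perp.}
\label{eq:spectrum}
\end{equation}
\end{theorem}

Let $E:\gM\to\gZ$ be the conditional expectation which preserves $\omega$. The vector $E(A)\Omega$ is the orthogonal projection of $A\Omega$ onto $\overline{\gZ\Omega}$.

\begin{corollary}[Mixing]\label{cor:mixing}
For every $A\in\gM$ we have $\tau_t(A)\to E(A)$ weakly as $t\to\pm\infty$. In particular $[\tau_t(A),B]\to0$ weakly for all $A,B\in\gM$. If $\gM$ is a factor, every normal state converges to $\omega$ under the time evolution.
\end{corollary}

Indeed, \eqref{eq:spectrum} and the Riemann--Lebesgue lemma give $\tau_t(A)\Omega\rightharpoonup E(A)\Omega$. The same then holds on the dense set $\gM'\Omega$, and hence on $\cH$. Since $E(A)$ is central, we also obtain
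$$\sum_j\omega\big(B_j^*\tau_t(A)B_j\big)\longrightarrow\sum_j\omega\big(B_j^*B_jE(A)\big)=\omega(A).$$
By~\eqref{eq:Green}, applied to the chosen subsequence of cubes, this is~\eqref{eq:return}. Suitable subsequences exist by the Arzel\`a--Ascoli theorem. Thus Theorem~\ref{thm:return} follows from Theorem~\ref{thm:spectrum}.

\subsection{The role of the assumptions}
Some interaction is necessary. If $\theta\equiv0$ and $h+U$ has an eigenfunction $\varphi$, then $a^*(\varphi)a(\varphi)$ is conserved and is not central. Theorem~\ref{thm:spectrum} says that any interaction as above, however weak or remote, destroys all such conserved quantities.

The leads are essential to our argument, and we do not settle the fully translation-invariant case $\theta\equiv1$. We also obtain no rate of convergence. In contrast with the perturbative works~\cite{FMU,JOP,CMP}, we do not treat leads at different temperatures.

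\section{Scattering through the leads}

Let $\cS_\cK=\{f:\widehat f\in C_c^\infty(\cK)\}$ and write $f_t=e^{-ith}f$. A free wave packet in $\cS_\cK$ arrives through one lead and leaves through the opposite one. Cook's method then produces asymptotic fields, as in~\cite{Robinson,BM}.

\begin{proposition}[Asymptotic fields]\label{prop:fields}
For $f\in\cS_\cK$, the limits
$$a_\pm(f)=\lim_{t\to\pm\infty}\tau_t\big(a(f_t)\big)$$
exist in the strong$^*$ topology. They satisfy $\tau_s(a_\pm(f))=a_\pm(e^{ish}f)$, and they are entire analytic for $\tau$.
\end{proposition}

Let $\cB$ be the set of all the operators $a_+(f)^\#$ and $a_-(f)^\#$ with $f\in\cS_\cK$. The main step towards Theorem~\ref{thm:spectrum} is the following.

\begin{theorem}[Commutant of the asymptotic fields]\label{thm:commutant}
Let $\sigma\in\{1,-1\}$, and let $X\in\gM$ satisfy
\begin{equation}
\Pi X\Pi=\sigma X\qquad\text{and}\qquad Xb=\sigma bX\quad\text{for all }b\in\cB.
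\label{eq:commutes}
\end{equation}
Then $X\in\gZ$ if $\sigma=1$, and $X=0$ if $\sigma=-1$.
\end{theorem}

Here is the picture behind the proof. A particle which crosses the gas with velocity $\lambda e$, where $e\in\cK$ and $\lambda\gg1$, sees the other particles frozen. It acquires the phase $\lambda^{-1}\int\Phi(x+se)\,ds$, where
$$\Phi(x)=N\big(W(x,\cdot)\big)$$
is the potential created by the gas. This is an operator-valued form of the high-velocity limit of Enss and Weder~\cite{EW}. It shows that $X$ commutes with $N(u)$ for certain functions $u$.

These line integrals need not determine the density, because only a small set of directions is available. But $X$ now also commutes with the unitary $e^{i\lambda N(u)}$, which gives the momentum $\lambda\nabla u(y)$ to a particle located at $y$. If $\nabla u(y)\in\cK$, this particle is shot into a lead before the gas can react, and it becomes an outgoing particle. Hence $X$ commutes, up to the sign $\sigma$, with the fields near $y$.

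Conjugation by a large phase is a known device in quantum control~\cite{DN}. The joint use of $t\to+\infty$ and $t\to-\infty$ is analogous to the Hopf argument for mixing~\cite{Coudene}.

\section{Proofs}

\subsection{Proof of Proposition~\ref{prop:local}: the local bounds}
We use localization in Fock space, see~\cite{DG} and~\cite[Appendix~A]{HLS}. Put
$$\chi_1(x)=\chi(x)=\tfrac12e^{-\sqrt{1+|x-z|^2}},\qquad\chi_2=\sqrt{1-\chi^2}.$$
The isometry $u\mapsto(\chi_1u,\chi_2u)$ induces an isometry of $\cF(\Lambda_n)$ into $\cF(\Lambda_n)\otimes\cF(\Lambda_n)$. Let $\psi_1,\psi_2$ be the marginals of the image of $\psi$. Denote by $\gamma$, $\varrho$ and $\varrho^{(2)}$ the one-particle density matrix, the density and the pair density of $\psi$. Then $\psi_i$ has the density matrix $\chi_i\gamma\chi_i$ and the pair density $\chi_i(x)^2\chi_i(y)^2\varrho^{(2)}(x,y)$.

Let $F(\psi)=\psi(H_n)-\beta^{-1}S(\psi)$ be the free energy. We use the subadditivity of the entropy, the positivity of $W$, and the IMS formula together with $|\nabla\chi_1|^2+|\nabla\chi_2|^2\leq2\chi^2$. They give
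$$F(\psi_1)+F(\psi_2)\leq F(\psi)+\int\chi^2\varrho.$$
Since $F(\psi_2)\geq F(\omega_n)=F(\psi)-\beta^{-1}S(\psi|\omega_n)$, it follows that
$$F(\psi_1)\leq\beta^{-1}S(\psi|\omega_n)+\int\chi^2\varrho.$$
On the other hand, the Gibbs principle for free fermions in a harmonic trap yields
$$\tr\big((-\tfrac14\Delta+|x-z|^2)\chi\gamma\chi\big)-\beta^{-1}S(\psi_1)\geq-\beta^{-1}\tr_{L^2(\R^d)}e^{-\beta(-\Delta/4+|x|^2)}.$$
Let $m=\sup_{z}\psi(N_z)$, which is finite. Since $\int(1+|x-z|^2)\chi^2\varrho\leq Cm$, the last two inequalities imply
\begin{multline}
\tr\big((-\Delta)\chi\gamma\chi\big)+\iint\chi(x)^2\chi(y)^2W(x,y)\varrho^{(2)}(x,y)\,dx\,dy\\
\leq C\big(1+S(\psi|\omega_n)+m\big).
\label{eq:before-LT}
\end{multline}

By the Pauli principle we have $0\leq\chi\gamma\chi\leq1$. The Lieb--Thirring inequality~\cite{LT} and H\"older's inequality therefore give
$$\tr\big((-\Delta)\chi\gamma\chi\big)\geq c\int(\chi^2\varrho)^{1+2/d}\geq c'\,\psi(N_z)^{1+2/d}.$$
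Taking the supremum over $z$, we find $m^{1+2/d}\leq C(1+S(\psi|\omega_n)+m)$. Thus $m\leq C(1+S(\psi|\omega_n))$, and $m$ can be dropped from~\eqref{eq:before-LT}.

The bound on $T_z$ now follows from $\chi^2|\nabla u|^2\leq2|\nabla(\chi u)|^2+2\chi^2|u|^2$. Finally, $w(0)>0$ by (A1). We split $D_z$ into a fixed number of sets $D$ so small that $w\geq w(0)/2$ on $D-D$. For each of them,
$$\psi\big(N(\theta\1_D)^2\big)\leq\frac2{w(0)}\iint_{D\times D}W\varrho^{(2)}+\psi(N_z).$$
With~\eqref{eq:before-LT}, this gives the bound on $M_z^2$.\qed

\subsection{Proof of Proposition~\ref{prop:limit}: the infinite system}
We begin with the interaction term of the field equation. Write $w(x)=\int\widetilde w(k)e^{ik\cdot x}dk$ with $\widetilde w\in L^1$, and put
$$\varphi_{z,k}=\theta e^{ik\cdot x}\1_{D_z},\qquad f_{z,k}=\theta e^{ik\cdot x}\1_{Q_z}f,\qquad\norm{f}_\Sigma=\sum_{z\in\Z^d}\norm{\1_{\Sigma\cap Q_z}f}_{L^2}.$$
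We define $I(f)=a(Uf)+J(f)$, where
\begin{equation}
J(f)=\sum_z\int\widetilde w(k)\,N(\varphi_{z,k})\,a(f_{z,k})\,dk.
\label{eq:J}
\end{equation}
In the usual notation, $J(f)=\int\overline{f(x)}\Phi(x)a_x\,dx$. For $f\in C_c^\infty(\Lambda_n)$ the anticommutation relations give
\begin{equation}
[H_n,a(f)]=-a(hf)-I(f).
\label{eq:commutator}
\end{equation}
We have $|N(\varphi_{z,k})|\leq M_z\leq N_z$ and $[N(\varphi),a(g)]=-a(\overline\varphi g)$. Moreover $a(f_{z,k})$ lowers $N_z$ by one. Consequently
\begin{align}
\norm{I(f)^\#\Psi}&\leq C\norm{f}_\Sigma\,\sup_z\norm{(1+M_z)\Psi},\label{eq:I-op}\\
|\pscal{\Psi,I(f)\Psi'}|&\leq C\norm{f}_\Sigma\,\sup_z\norm{(1+N_z)^{1/2}\Psi}\,\norm{(1+N_z)^{1/2}\Psi'}.\label{eq:I-form}
\end{align}
The definition~\eqref{eq:J} and these two bounds are valid in any locally normal representation, on vectors with $\sup_z\norm{M_z\Psi}<\infty$. The adjoint is taken term by term.

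The construction of the limit is a variant of the method of Green's functions~\cite[Sec.~6.3.4]{BR} and of Ocneanu's ultraproduct~\cite{Ocneanu,AH}. Let $\norm{A}_n=\omega_n(A^*A)^{1/2}$ and
$$A^\eps=(2\pi\eps)^{-1/2}\int e^{-t^2/(2\eps)}\tau_t(A)\,dt.$$
We use the latter notation for each of our dynamics. Since $B^\eps\rho_n^{1/2}=\rho_n^{1/2}\tau^n_{-i\beta/2}(B^\eps)$, we have
\begin{equation}
\norm{AB^\eps}_n\leq C_\eps\norm{A}_n\norm{B}.
\label{eq:right}
\end{equation}
Let $\cE$ be the set of bounded sequences $A=(A_n)$ of operators on $\cF(\Lambda_n)$ such that
$$\lim_{t\to0}\ \sup_n\norm{\tau^n_t(A_n^\#)-A_n^\#}_n=0.$$
This condition is not affected by a change of finitely many terms. For $A,B\in\cE$ we have $\sup_n\norm{B_n-B_n^\eps}_n\to0$ as $\eps\to0$, and
$$\norm{(\tau_t^n(A_n)-A_n)B_n}_n\leq2\norm{A}\norm{B_n-B_n^\eps}_n+C_\eps\norm{B}\norm{\tau^n_t(A_n)-A_n}_n.$$
It follows that $\cE$ is a $C^*$-algebra, invariant under the termwise dynamics, and that the correlation functions of its elements are equicontinuous in time.

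Let $(\widetilde\cH,\pi,\Omega)$ be the GNS representation of the invariant state $\Lim\omega_n$ on $\cE$. The dynamics is implemented by a strongly continuous group $e^{itL}$, and $\pi(A^\eps)=\pi(A)^\eps$ by equicontinuity. The KMS identity holds termwise on the $*$-algebra generated by the analytic elements $A^\eps$, whose image is weakly dense in $\pi(\cE)''$. Thus $\Omega$ defines a KMS state of $\pi(\cE)''$. It is therefore separating, with modular operator $e^{-\beta L}$ \cite[Cor.~5.3.9 and Thm.~5.3.10]{BR}.

We now show that every local operator, viewed as a constant sequence, belongs to $\cE$. For $a(f)$ with $f\in C_c^\infty$, this holds because $\norm{[H_n,a^\#(f)]}_n$ is bounded by~\eqref{eq:commutator}, \eqref{eq:I-op} and~\eqref{eq:local}. Next, \eqref{eq:local} bounds the expectation in $\omega_n$ of the second quantization of $1-\Delta$ on a ball $D$, with Neumann conditions. This operator has compact resolvent on $\cF(D)$. The restrictions of the $\omega_n$ to $\gA(D)$ therefore form a relatively compact set in trace norm. By Kaplansky's theorem, any $A\in\gA(D)$ is the strong$^*$ limit of a bounded sequence of polynomials $A_k$ in the $a^\#(f)$, $f\in C_c^\infty(D)$. Compactness gives $\sup_n\norm{(A-A_k)^\#}_n\to0$, and so $A\in\cE$.

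Compactness also shows that $\Lim\omega_n$ is normal on $\gA(D)$. Since $\Omega$ is separating, $\pi$ is normal there. We obtain Proposition~\ref{prop:limit} by restricting to the invariant subalgebra $\gM$ and to $\cH=\overline{\gM\Omega}$.\qed

\subsection{Proof of Proposition~\ref{prop:fields}: the asymptotic fields}
We call $\Psi\in\cH$ \emph{tame} if
$$[\Psi]:=\sup_{t\in\R,\ z\in\Z^d}\norm{(1+M_z)e^{-itL}\Psi}<\infty.$$
Tame vectors form a linear space which is invariant under $e^{itL}$ and $\gM'$. The first lemma provides a supply of them.

\begin{lemma}\label{lem:tame}
If $A\in\gM$ and $A\Omega\in D(|L|^{1/2})$, then $A\Omega$ is tame. In particular, all vectors in $\gM'\Omega$ are tame.
\end{lemma}

\begin{proof}
Let first $A\neq0$ act on $\cF(\Lambda_n)$, with $\norm{A}\leq1$ and $[H_n,A]$ bounded. Put $r=\omega_n(A^*A)$. The state $\psi$ with density matrix $r^{-1}A\rho_nA^*$ has finite energy. The operator $\eta=\rho_n^{1/2}A^*A\rho_n^{1/2}$ has the same non-zero eigenvalues as $A\rho_nA^*$. Since $\eta\leq\rho_n$, operator monotonicity gives $\tr\eta\log\eta\leq\tr\eta\log\rho_n$. Hence
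$$r\,S(\psi|\omega_n)\leq\beta\,\omega_n\big(A^*[H_n,A]\big)-r\log r.$$
By~\eqref{eq:local} and homogeneity we get, now for any value of $\norm{A}$,
$$\omega_n(A^*M_z^2A)\leq C\Big(\norm{A}^2+\big|\omega_n\big(A^*[H_n,A]\big)\big|\Big).$$
We apply this to $A_n^\eps$, where $(A_n)\in\cE$, and we pass to the limit after truncating $M_z$. The result is
\begin{equation}
\norm{M_zA^\eps\Omega}^2\leq C\Big(\norm{A}^2+\norm{|L|^{1/2}e^{-\eps L^2/2}A\Omega}^2\Big)
\label{eq:tame}
\end{equation}
for $A\in\pi(\cE)$. It extends to $A\in\gM$ by Kaplansky's theorem and the lower semicontinuity of $\Psi\mapsto\norm{M_z\Psi}$. We conclude by letting $\eps\to0$ and replacing $A$ by $\tau_{-t}(A)$.
\end{proof}

\begin{lemma}[Field equation]\label{lem:field}
Let $f$ be a Schwartz function. Then $a^\#(f)\Omega\in D(L)$ and
\begin{equation}
La(f)\Omega=-\big(a(hf)+I(f)\big)\Omega,\qquad La^*(f)\Omega=\big(a^*(hf)+I(f)^*\big)\Omega.
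\label{eq:field}
\end{equation}
For every tame $\Psi$ we have, as a weak integral,
\begin{equation}
\big(\tau_t(a(f_t))-\tau_s(a(f_s))\big)\Psi=-i\int_s^t\tau_r\big(I(f_r)\big)\Psi\,dr,
\label{eq:Duhamel}
\end{equation}
and the adjoint identity holds on $\Psi$ as well.
\end{lemma}

\begin{proof}
Let $f\in C_c^\infty$ and $A\in\cE$. By~\eqref{eq:commutator},
$$\omega_n\big([H_n,A_n^\eps]^*a(f)\big)=-\omega_n\big((A_n^\eps)^*(a(hf)+I(f))\big).$$
Let $P_k$ be the projection onto states with at most $k$ particles in a large ball, which contains all the $D_z$ occurring in $I(f)$. Then $I(f)P_k$ is a bounded local operator. Replacing $I(f)$ by $I(f)P_k$ costs at most
$$\norm{I(f)^*A_n^\eps}_n\,\norm{1-P_k}_n\leq Ck^{-1/2},$$
uniformly in $n$, by~\eqref{eq:right}, \eqref{eq:I-op} and~\eqref{eq:local}. In the limit we have $I(f)P_k\Omega\to I(f)\Omega$, because $P_k$ commutes with the $M_z$. The vectors $\pi(A^\eps)\Omega$ span a core for $L$, so the first identity in~\eqref{eq:field} follows. The second is proved in the same way. Both extend to Schwartz functions since $L$ is closed.

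Differentiating $e^{itL}a^\#(f_t)\Omega$ gives~\eqref{eq:Duhamel} and its adjoint on $\Omega$, hence on $\gM'\Omega$. For a general tame $\Psi$, we take the scalar product with $\Psi'\in\gM'\Omega$ and use the adjoint identity on $\Psi'$. Such $\Psi'$ are dense, and the integrand in~\eqref{eq:Duhamel} has norm at most $C[\Psi]\norm{f_r}_\Sigma$.
\end{proof}

The last lemma quantifies the escape into the leads. We write $p=-i\nabla$.

\begin{lemma}[Propagation]\label{lem:propagation}
Let $\kappa\in C_c^\infty(\cK)$ and let $D$ be a ball. For all $g\in L^2(D)$, $\lambda\geq1$ and $t\in\R$,
\begin{equation}
\norm{e^{-ith}\kappa(p/\lambda)g}_\Sigma\leq C_{\kappa,D}\,(1+\lambda|t|)^{-4}\norm{g}_{L^2}.
\label{eq:propagation}
\end{equation}
\end{lemma}

\begin{proof}
With $s=\lambda t$, the operator has the kernel
$$e^{it\mu}\Big(\frac{\lambda}{2\pi}\Big)^d\int\kappa(k)\,e^{i\lambda(k\cdot(x-y)-s|k|^2/2)}\,dk.$$
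If $x\notin\cK$ and $k\in\supp\kappa$, then $x=sk$ forces $x=0$ and $s=0$. By homogeneity and compactness,
$$|x-y-sk|\geq c(|x|+|s|)-C\qquad\text{for }x\in\Sigma,\ y\in D,\ k\in\supp\kappa.$$
When $|x|+|s|$ exceeds a fixed constant, integration by parts thus bounds the kernel by $C_j\lambda^{d-j}(|x|+|s|)^{-j}$ for every $j$. We take $j=d+5$ and sum over the cubes. This leaves a bounded number of cubes, for bounded $s$, where we use the $L^2$ bound.
\end{proof}

Any $f\in\cS_\cK$ can be written as $\kappa(p)g$: choose $g\in C_c^\infty$ with $\widehat g\neq0$ on $\supp\widehat f$. Therefore $\norm{f_t}_\Sigma\leq C_f(1+|t|)^{-4}$. By~\eqref{eq:Duhamel}, the uniformly bounded operators $\tau_t(a(f_t))^\#$ converge on all tame vectors, hence strongly. We record that
\begin{equation}
\norm{\big(a_\pm(f)-\tau_t(a(f_t))\big)^\#\Psi}\leq C[\Psi]\ \bigg|\int_t^{\pm\infty}\norm{f_r}_\Sigma\,dr\bigg|.
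\label{eq:remainder}
\end{equation}
The covariance under $\tau_s$ follows from the definition. Since $\norm{a_\pm(f)}\leq\norm{f}$ and $\widehat f$ has compact support, $s\mapsto a_\pm(e^{i\overline sh}f)$ is an entire extension.\qed

\subsection{Proof of Theorem~\ref{thm:commutant}: the commutant}
We need two more lemmas, which are proved at the end of this subsection. The first one controls the gas after a strong kick.

\begin{lemma}[Phase kicks]\label{lem:kick}
Let $u\in C_c^\infty(\R^d,\R)$, $\lambda\geq1$ and $G_\lambda=e^{i\lambda N(u)}$. Then $G_\lambda\Omega\in D(|L|^{1/2})$ and
\begin{equation}
\sup_z\norm{(1+N_z)^{1/2}e^{-itL}G_\lambda\Omega}\leq C_u(1+\lambda|t|).
\label{eq:kick}
\end{equation}
\end{lemma}

\begin{lemma}[High-velocity limit]\label{lem:Born}
Let $e\in\cK$ and $f\in C_c^\infty(\R^d)$, and let $\kappa\in C_c^\infty(\cK)$ be equal to $1$ near $e$. Put $f^\lambda=\kappa(p/\lambda)e^{i\lambda e\cdot x}f\in\cS_\cK$ and
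$$S_\lambda=i\lambda\big\{a_+(f^\lambda)-a_-(f^\lambda),\,a_-(f^\lambda)^*\big\},$$
where $\{\cdot,\cdot\}$ is the anticommutator. For all tame $\Psi_1,\Psi_2$,
\begin{multline}
\lim_{\lambda\to\infty}\pscal{\Psi_1,S_\lambda\Psi_2}\\
=\int_\R\int_{\R^d}|f(x-se)|^2\pscal{\Psi_1,(U(x)+\Phi(x))\Psi_2}\,dx\,ds.
\label{eq:Born}
\end{multline}
\end{lemma}

Since $\cB$ is invariant under $\tau_t$ and under adjoints, the relations~\eqref{eq:commutes} also hold for $X^*$, $\tau_t(X)$ and $X^\eps$. It suffices to prove the theorem for $X^\eps$. We may thus assume that $X$ and $X^*$ preserve $D(L)$ and have bounded commutators with $L$. By interpolation they preserve $D(|L|^{1/2})$.

\subsubsection*{Step 1. Line integrals of the potential}
Let $\Psi$ and $\Psi'$ be vectors of the form
\begin{equation}
A'e^{iN(\varphi)}\Omega,\qquad A'\in\gM',\quad\varphi\in C_c^\infty(\R^d,\R).
\label{eq:vectors}
\end{equation}
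By Lemmas~\ref{lem:tame} and~\ref{lem:kick}, the vectors $\Psi$, $\Psi'$, $X^*\Psi$ and $X\Psi'$ are tame. The function
$$F(x)=\pscal{X^*\Psi,\Phi(x)\Psi'}-\pscal{\Phi(x)\Psi,X\Psi'}$$
is bounded and continuous, and it vanishes outside $\Sigma$. The operator $X$ commutes with $S_\lambda$, which is quadratic in the elements of $\cB$. We apply~\eqref{eq:Born} to the pairs $(X^*\Psi,\Psi')$ and $(\Psi,X\Psi')$ and subtract. The terms with $U$ cancel, and we get
$$\int_{\R^d}|f(x)|^2\int_\R F(x+se)\,ds\,dx=0.$$
For $x$ in a compact set, only a bounded set of $s$ contributes. The inner integral is therefore continuous, and it vanishes because $f$ is arbitrary. In other words,
\begin{equation}
\pscal{X^*\Psi,N(u)\Psi'}=\pscal{N(u)\Psi,X\Psi'}
\label{eq:form}
\end{equation}
for every $u$ in the real linear span $\cV\subset C_c^\infty(\R^d)$ of the functions
$$u_{x,e}(y)=\int_\R W(x+se,y)\,ds,\qquad x\in\R^d,\ e\in\cK.$$
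Tame vectors lie in the domain of $N(u)$, since $u$ has compact support and $|u|\leq C\theta$. The set~\eqref{eq:vectors} is dense and invariant under $e^{irN(u)}$. By~\eqref{eq:form}, the derivative of $r\mapsto\pscal{e^{irN(u)}\Psi,Xe^{irN(u)}\Psi'}$ vanishes. Hence
\begin{equation}
[X,e^{iN(u)}]=0\qquad\text{for all }u\in\cV.
\label{eq:gauge}
\end{equation}

\subsubsection*{Step 2. Kicks are available in all directions}
Let $O=\{\theta>0\}$ and $y\in O$. We claim that
\begin{equation}
\{\nabla u(y):\ u\in\cV\}=\R^d.
\label{eq:gradients}
\end{equation}
If not, there is $\xi\neq0$ such that the compactly supported function
$$\varphi(x)=\xi\cdot\nabla_yW(x,y)=\theta(x)\Big(w(x-y)\,\xi\cdot\nabla\theta(y)-\theta(y)\,\xi\cdot\nabla w(x-y)\Big)$$
has zero integral along every line with direction in $\cK$. Then $\widehat\varphi$ vanishes on $\bigcup_{e\in\cK}e^\perp$, a set with non-empty interior since $d\geq2$. As $\widehat\varphi$ is entire, $\varphi=0$.

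At $x=y$ we have $\nabla w(0)=0$ and $w(0)>0$, so $\xi\cdot\nabla\theta(y)=0$. Taking $x$ close to $y$, we then find that $\xi\cdot\nabla w=0$ near the origin. This contradicts (A1) and proves~\eqref{eq:gradients}.

\subsubsection*{Step 3. The fields in the interacting region}
Let $y\in O$, and choose $u\in\cV$ with $\nabla u(y)\in\cK$. Let $f\in C_c^\infty$ be supported in the open set where $\nabla u\in\cK$. Choose $\kappa\in C_c^\infty(\cK)$ equal to $1$ on $\nabla u(\supp f)$, and put
$$g^\lambda=\kappa(p/\lambda)e^{i\lambda u}f\in\cS_\cK,\qquad G_\lambda=e^{i\lambda N(u)}.$$
If $\check\kappa$ denotes the convolution kernel of $\kappa(p)$, then
$$e^{-i\lambda u(x)}g^\lambda(x)=\int\check\kappa(\eta)\,e^{i\lambda(u(x-\eta/\lambda)-u(x))}f(x-\eta/\lambda)\,d\eta.$$
By dominated convergence this tends to $\kappa(\nabla u)f=f$ in $L^2$. Thus
$$G_\lambda^*\,a(g^\lambda)\,G_\lambda=a(e^{-i\lambda u}g^\lambda)\longrightarrow a(f)$$
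in norm. For $\Psi,\Psi'\in\gM'\Omega$, we combine~\eqref{eq:Duhamel}, \eqref{eq:I-form}, \eqref{eq:propagation} and~\eqref{eq:kick} to obtain
$$\big|\pscal{G_\lambda\Psi,\big(a_+(g^\lambda)-a(g^\lambda)\big)G_\lambda\Psi'}\big|\leq C\int_0^\infty\frac{(1+\lambda t)^2}{(1+\lambda t)^4}\,dt=\frac C\lambda.$$
The operators involved are uniformly bounded, and therefore
\begin{equation}
G_\lambda^*\,a_+(g^\lambda)\,G_\lambda\longrightarrow a(f)\qquad\text{weakly as }\lambda\to\infty.
\label{eq:reconstruction}
\end{equation}
From~\eqref{eq:commutes}, \eqref{eq:gauge} and~\eqref{eq:reconstruction} we deduce that
\begin{equation}
Xa^\#(f)=\sigma a^\#(f)X.
\label{eq:inside}
\end{equation}
By a partition of unity and by density, \eqref{eq:inside} holds for all $f\in L^2(O)$. It also holds with $\tau_t(X)$ in place of $X$.

\subsubsection*{Step 4. The remaining fields}
By~\eqref{eq:inside} and local normality, $\tau_t(X)$ commutes with the spectral projections of $N(\varphi_{z,k})$. In view of~\eqref{eq:J}, we get
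\begin{equation}
\pscal{J(f)^*\Psi,\tau_t(X)\Psi'}=\sigma\pscal{\Psi,\tau_t(X)J(f)\Psi'}
\label{eq:J-commutes}
\end{equation}
for all $f\in C_c^\infty(\R^d)$, all $t$ and all tame $\Psi,\Psi'$. Now fix $\Psi,\Psi'\in\gM'\Omega$ and define a bounded function $v:\R\to L^2(\R^d)$ by
$$\pscal{f,v(t)}=\pscal{\Psi,\big(\tau_t(a(f))X-\sigma X\tau_t(a(f))\big)\Psi'}.$$
We differentiate with the help of~\eqref{eq:field}. The terms containing $J(f)$ cancel by~\eqref{eq:J-commutes}, and what remains is
$$i\frac{d}{dt}\pscal{f,v(t)}=\pscal{(h+U)f,v(t)},\qquad f\in C_c^\infty(\R^d).$$
Since $C_c^\infty$ is a core for $h_U:=h+U$, we have $v(t)=e^{-ith_U}v(0)$. By Step~3, $v(t)$ vanishes on $O$ for all $t$. Hence $\phi(h_U)v(0)$ vanishes on $O$ for every bounded Borel function $\phi$.

We conclude by reducing to an elliptic equation, as in~\cite{Masuda}. For $r>0$, the function
$$V(s,\cdot)=\cosh\big(s\sqrt{2h_U}\big)\,\1(|h_U|\leq r)\,v(0)$$
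belongs to $H^2_{\rm loc}(\R^{1+d})$, vanishes on $\R\times O$, and solves $\Delta_{s,x}V=2(U-\mu)V$. An $H^2_{\rm loc}$ function with $|\Delta V|\leq C|V|$ which vanishes on a non-empty open set is identically zero~\cite[Thm.~XIII.63]{RS}. Since $r$ is arbitrary, $v=0$.

The same argument applies to $X^*$. Thus $X\tau_t(a^\#(f))=\sigma\tau_t(a^\#(f))X$ for all $t$ and $f$, and these fields generate $\gM$. If $\sigma=1$, then $X$ is central. If $\sigma=-1$, then $XA=\Pi A\Pi X$ for all $A\in\gM$. The choice $A=X^*$ gives $XX^*+X^*X=0$, so $X=0$.\qed

\medskip
We now turn to the two lemmas.

\begin{proof}[Proof of Lemma~\ref{lem:kick}]
We work first in $\Lambda_n$, with the states $\psi_t=\omega_n(G_\lambda^*\tau^n_t(\cdot)G_\lambda)$. They all have the entropy of $\omega_n$ and the energy of $\psi_0$. The form $G_\lambda^*H_nG_\lambda-H_n$ is the second quantization of
$$\tfrac\lambda2(p\cdot\nabla u+\nabla u\cdot p)+\tfrac{\lambda^2}2|\nabla u|^2.$$
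Proposition~\ref{prop:local} for $\omega_n$ therefore gives
\begin{equation}
S(\psi_t|\omega_n)=\beta\big(\psi_0(H_n)-\omega_n(H_n)\big)\leq C\lambda^2.
\label{eq:energy}
\end{equation}
Applying the proposition to $\psi_t$, we get $\psi_t(T_z)\leq C\lambda^2$ for all $t$ and $z$.

Let $m(t)=\sup_{|s|\leq|t|}\sup_z\psi_s(N_z)$, which is finite. The kick does not change the density, so $m(0)\leq C$. Choose $\zeta\in C_c^\infty$ with $\zeta\geq\1_{D_0}$. The continuity equation and the Cauchy--Schwarz inequality for the current yield
$$\Big|\frac d{dt}\psi_t\big(N(\zeta(\cdot-z))\big)\Big|\leq C\,m(t)^{1/2}\sup_{z'}\psi_t(T_{z'})^{1/2}\leq C\lambda\,m(t)^{1/2}.$$
Thus $m(t)\leq C+C\lambda|t|m(t)^{1/2}$, that is, $m(t)\leq C(1+\lambda|t|)^2$ uniformly in $n$. Truncating $N_z$ and passing to the limit gives~\eqref{eq:kick}.

Next, let $E_j$ be the eigenvalues of $H_n$, let $r_j$ be their Gibbs weights, and let $G_{jk}$ be the matrix of $G_\lambda$ in the eigenbasis. The function $\omega_n(G_\lambda^*\tau_t^n(G_\lambda))$ is the characteristic function of the probability measure
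$$\nu_n=\sum_{j,k}r_k|G_{jk}|^2\delta_{E_j-E_k}.$$
We have $\int e^{-\beta s}d\nu_n(s)=1$, and $\int s\,d\nu_n(s)\leq C\lambda^2$ by~\eqref{eq:energy}. Since $|s|\leq s+2\beta^{-1}e^{-\beta s}$, it follows that $\int|s|\,d\nu_n\leq C\lambda^2$. The $\nu_n$ are thus tight. By~\eqref{eq:Green}, their weak limit along the ultrafilter is the spectral measure of $G_\lambda\Omega$, which inherits the bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:Born}]
Write $I_t=\tau_t(I(f^\lambda_t))$. By~\eqref{eq:Duhamel},
$$\pscal{\Psi_1,S_\lambda\Psi_2}=\lambda\int_\R\Big(\pscal{I_t^*\Psi_1,a_-(f^\lambda)^*\Psi_2}+\pscal{a_-(f^\lambda)\Psi_1,I_t\Psi_2}\Big)dt.$$
We replace $a_-(f^\lambda)$ by $\tau_t(a(f_t^\lambda))$ under the integral. By~\eqref{eq:I-op}, \eqref{eq:remainder} and~\eqref{eq:propagation}, the error is at most
$$C\lambda[\Psi_1][\Psi_2]\Big(\int_\R\norm{f^\lambda_t}_\Sigma\,dt\Big)^2=O(\lambda^{-1}).$$
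After the change of variables $t=s/\lambda$ we are left with
\begin{equation}
\int_\R\big\langle e^{-isL/\lambda}\Psi_1,\{I(g),a^*(g)\}\,e^{-isL/\lambda}\Psi_2\big\rangle\,ds,\qquad g=f^\lambda_{s/\lambda}.
\label{eq:first-order}
\end{equation}
The integrand is bounded by $C(1+|s|)^{-4}$, so it suffices to compute its limit for fixed $s$.

From~\eqref{eq:J} and the identity
$$\{N(\varphi)a(g'),a^*(g)\}=\pscal{g',g}N(\varphi)-a^*(\varphi g)a(g')$$
we obtain, on tame vectors,
\begin{multline}
\{I(g),a^*(g)\}=\int|g(x)|^2\big(U(x)+\Phi(x)\big)dx\\
-\sum_z\int\widetilde w(k)\,a^*(\varphi_{z,k}g)\,a(g_{z,k})\,dk.
\label{eq:direct-exchange}
\end{multline}
Moreover,
\begin{equation}
g=e^{i\lambda e\cdot x-is\lambda|e|^2/2}\;e^{-ise\cdot p}\,e^{-ish/\lambda}\,\kappa(e+p/\lambda)f.
\label{eq:Galilei}
\end{equation}
Hence $|g|^2\to|f(\cdot-se)|^2$ in $L^1$. We also have $\norm{\Phi(x)e^{-itL}\Psi_j}\leq C[\Psi_j]$ for all $x$ and $t$. This implies that
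$$\pscal{e^{-isL/\lambda}\Psi_1,\Phi(x)e^{-isL/\lambda}\Psi_2}\longrightarrow\pscal{\Psi_1,\Phi(x)\Psi_2}$$
uniformly in $x$. The first term of~\eqref{eq:direct-exchange} thus produces the right side of~\eqref{eq:Born}.

For the second term, \eqref{eq:Galilei} shows that $g_{z,k}\rightharpoonup0$ weakly in $L^2(Q_z)$. Then $a(g_{z,k})\to0$ strongly on $\cF(D_z)$, and by local normality also on $\cH$. The sum over $z$ converges uniformly in $\lambda$, by the kernel bound in the proof of Lemma~\ref{lem:propagation}, and $\widetilde w$ is integrable. The second term of~\eqref{eq:direct-exchange} is therefore uniformly bounded and tends to zero strongly. It does not contribute to the limit of~\eqref{eq:first-order}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:spectrum}: the spectrum}
We recall from modular theory that every entire analytic $Y\in\gM$ has a partner $Y'\in\gM'$ with $Y'\Omega=Y\Omega$. For $b\in\cB$ we may thus define the bounded operator
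$$\partial_b=b-b'\Pi.$$
If $Y\in\gM$ and $\Pi Y\Pi=\sigma Y$, then $\partial_bY\Omega=(bY-\sigma Yb)\Omega$. Let $P_{\rm s}$ be the projection onto the singular subspace of $L$, eigenvectors included.

\subsubsection*{Step 1. We have $\partial_bP_{\rm s}=0$}
We take $b=a_+(f)^\#$. For $a_-(f)^\#$ one only has to reverse the sign of $t$. Let $g\in C_c^\infty$ and split
$$b=\tau_t(a(f_t))^\#+R_t.$$
The anticommutator of the first term with $\tau_t(a^\#(g))$ is a scalar of modulus at most $|\pscal{f_t,g}|$. This decays faster than any power of $t$, because $\widehat f$ vanishes near the origin. The vector $a^\#(g)\Omega$ is tame by Lemmas~\ref{lem:tame} and~\ref{lem:field}. We can therefore use~\eqref{eq:remainder} to estimate $R_t$ on $\Omega$ and on $e^{itL}a^\#(g)\Omega$. This gives
\begin{equation}
\norm{\{b,\tau_t(y)\}\Omega}=O(t^{-3})\qquad\text{as }t\to+\infty
\label{eq:decay}
\end{equation}
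for $y=a^\#(g)$. The left side is bounded on $\R$, so~\eqref{eq:decay} also holds for the analytic elements $y=\tau_s(a^\#(g))^\eps$.

Let $Y=y_1\cdots y_k$ be a product of such elements, with $k\geq0$. The vectors $Y\Omega$ are total in $\cH$, and
$$\partial_be^{itL}Y\Omega=\sum_{j=1}^k(-1)^{j-1}\tau_t(y_1\cdots y_{j-1})\,\{b,\tau_t(y_j)\}\,\tau_t(y_{j+1}\cdots y_k)\Omega.$$
We replace the last factor in each term by its partner in $\gM'$, whose norm does not depend on $t$. Then~\eqref{eq:decay} yields $\norm{\partial_be^{itL}Y\Omega}=O(t^{-3})$ as $t\to+\infty$.

For $\eta\in\cH$, let $\nu$ be the complex spectral measure defined by
$$\widehat\nu(t):=\int e^{its}d\nu(s)=\pscal{\partial_b^*\eta,e^{itL}Y\Omega}.$$
We have shown that $\widehat\nu\in L^2(0,\infty)$. Choose $\phi\in L^2(\R)$ whose Fourier transform, with the same convention, agrees with $\widehat\nu$ on $(0,\infty)$. The finite measure $(1-is)^{-1}(d\nu-\phi\,ds)$ has the Fourier transform
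$$\int_0^\infty e^{-r}(\widehat\nu-\widehat\phi)(t+r)\,dr=0\qquad\text{for }t>0.$$
By the theorem of F.~and M.~Riesz~\cite[Chap.~8]{Rudin}, a finite measure whose Fourier transform vanishes on a half-line is absolutely continuous. So $\nu$ is absolutely continuous, and $\pscal{\partial_b^*\eta,P_{\rm s}Y\Omega}=0$. This proves that $\partial_bP_{\rm s}=0$.

\subsubsection*{Step 2. From vectors to operators}
Let $\xi$ be a vector in the range of $P_{\rm s}$ which has bounded spectral support for $L$ and satisfies $\Pi\xi=\sigma\xi$. Such vectors are total in that range. By Step~1,
\begin{equation}
b'\xi=\sigma b\xi\qquad\text{for all }b\in\cB.
\label{eq:xi}
\end{equation}
Since $\xi\in D(e^{-\beta L/2})$, the operator $A'\Omega\mapsto A'\xi$ on $\gM'\Omega$ is closable, and its closure $T$ is affiliated with $\gM$ \cite[Prop.~2.5.9]{BR}. It satisfies $\Pi T\Pi=\sigma T$. By~\eqref{eq:xi},
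$$TbA'\Omega=TA'b'\Omega=A'b'\xi=\sigma bA'\xi=\sigma bTA'\Omega.$$
Hence $\sigma bT\subset Tb$ for all $b\in\cB$. Taking adjoints, and using that $\cB^*=\cB$, we also get $\sigma bT^*\subset T^*b$. Thus $b$ commutes with $T^*T$, and the bounded operator
$$X=T(1+T^*T)^{-1/2}\in\gM$$
satisfies~\eqref{eq:commutes}.

We apply Theorem~\ref{thm:commutant}. If $\sigma=-1$, then $T=0$ and $\xi=0$. If $\sigma=1$, then $T$ is affiliated with $\gZ$ and $\xi=T\Omega\in\overline{\gZ\Omega}$. Altogether,
$$P_{\rm s}\cH\subset\overline{\gZ\Omega}\subset\ker L\subset P_{\rm s}\cH,$$
which is~\eqref{eq:spectrum}.\qed

\end{document}
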